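\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\db}{\overline\partial}
\newcommand{\pd}{\partial}
\newcommand{\cc}{\mathbf C}
\newcommand{\zz}{\mathbf Z}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\ov}{\overline}
\newcommand{\cO}{\mathcal O}

\title{On $\overline\partial$-solutions on domains without boundary regularity in Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $\db u=f$ for a $(0,q)$ form $f$ on an arbitrary open set $\Om$ in a Stein manifold. We show that it is solvable on $\Om$ as soon as it is solvable on every relatively compact open subset. Hence the vanishing of Dolbeault cohomology passes to increasing unions, which extends the Behnke--Stein theorem to every degree. For bounded domains in $\cc^n$ with continuous boundary, we also extend Oka's theorem: vanishing in all degrees $\geq q$ is a local property of the boundary. The main tool is a quantitative form of Bernstein's inequality. Its algebraic form characterizes $q$-ample line bundles on projective manifolds by their asymptotic cohomology.
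\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be an open set in a Stein manifold $X$ of dimension $n$, and let $V$ be a holomorphic vector bundle on $X$. Denote by $Z^q(\Om,V)$ the space of smooth $\db$-closed $V$-valued $(0,q)$ forms on $\Om$, and by $H^q(\Om,V)$ its quotient by the exact forms. We omit $V$ when it is the trivial line bundle. For $q\geq1$, we call $\Om$ \emph{$q$-acyclic} if $H^p(\Om)=0$ for all $p\geq q$. Thus the $1$-acyclic open sets are the Stein ones, and every $q$-complete open set is $q$-acyclic by Andreotti--Grauert \cite{AG}. Our aim is to deduce the solvability of $\db u=f$ on $\Om$ from its solvability on smaller sets when $\pd\Om$ has no Levi form.

The first theorem needs no assumption on $\Om$.

\begin{thm}\label{main}
Let $\Om_1\subset\Om_2\subset\cdots$ be open sets in a Stein manifold $X$, with union $\Om$. Let $V$ be a holomorphic vector bundle on $X$ and let $q\geq0$.
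\begin{enumerate}
\item[(a)] Each compact set $K\subset\Om$ is contained in some $\Om_j$ such that, for all $m$, every form in $Z^q(\Om_j,V)$ can be approximated in $C^m(K)$ by forms in $Z^q(\Om,V)$.
\item[(b)] If $q\geq1$ and $f\in Z^q(\Om,V)$ is $\db$-exact on every $\Om_j$, then $f$ is $\db$-exact on $\Om$.
\end{enumerate}
\end{thm}

\begin{cor}\label{union}
Keep the notation of Theorem~\ref{main} and let $q\geq1$. If all $H^q(\Om_j,V)$ are zero (resp.\ Hausdorff), then $H^q(\Om,V)$ is zero (resp.\ Hausdorff). In particular, an increasing union of $q$-acyclic open sets in a Stein manifold is $q$-acyclic.
\end{cor}

We then pass from local to global solvability. We say that $\pd\Om$ is \emph{continuous} if, near each boundary point and after a real rotation, $\Om$ is the region above the graph of a continuous function.

\begin{thm}\label{levi}
Let $\Om$ be a bounded domain in $\cc^n$ with continuous boundary and let $q\geq1$. Suppose that each point of $\pd\Om$ has a neighborhood $B$ such that $\Om\cap B$ is $q$-acyclic. Then $\Om$ is $q$-acyclic.
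\end{thm}

The idea behind Theorem~\ref{main} also applies to the algebraic form of Andreotti--Grauert theory. Let $M$ be a connected complex projective manifold of dimension $n$. A line bundle $L$ on $M$ is \emph{$q$-ample} if, for each coherent sheaf $\mathcal F$, we have $H^i(M,\mathcal F\otimes L^m)=0$ for $i>q$ and large $m$. Set $\widehat h^i(L)=\limsup_m n!\,m^{-n}\dim H^i(M,L^m)$. This extends to rational classes by homogeneity \cite{Ku}.

\begin{thm}\label{ample}
Let $L,A$ be line bundles on $M$, with $A$ ample. Then $L$ is $q$-ample if and only if there is $t_0>0$ such that $\widehat h^i(L-tA)=0$ for all $i>q$ and all rational $t\in(0,t_0)$.
\end{thm}

\medskip

We recall what is known in degree one. An increasing union of Stein open sets is Stein, by Behnke--Stein \cite{BS} in $\cc^n$ and by Docquier--Grauert \cite{DG} in a Stein manifold. Kajiwara \cite{Ka} used envelopes of holomorphy to treat increasing unions of Cousin~I domains; this is the closest precedent for Theorem~\ref{main}. For $q=1$, Theorem~\ref{levi} is contained in the solution of the Levi problem by Oka, Bremermann and Norguet. The ambient Stein manifold cannot be dropped from Corollary~\ref{union}: Forn{\ae}ss \cite{Fo} found an increasing union of Stein manifolds that is not Stein, and such a union has $H^1\neq0$ by Markoe \cite{Ma}.

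In higher degrees, the passage from smaller sets to $\Om$ has relied on the Levi form or on exhaustion functions. Recall that a relatively compact $C^2$ domain satisfies the condition $a_q$ if its Levi form has $n-q$ positive or $q+1$ negative eigenvalues at each boundary point. On such a domain, H\"ormander \cite[Sect.~3.4]{Ho} showed that $H^q$ is finite dimensional and that exactness can be tested on a fixed compact part. Gong \cite{Go} made this stable under $C^2$ perturbations, and combined it with Grauert bumping to obtain regular solutions whenever an $L^2_{loc}$ solution exists. Theorem~\ref{main}(b) shows that, on any open set in a Stein manifold, the existence of such a solution can be tested on the family of all compact parts. For $C^2$ boundaries, Theorem~\ref{levi} follows from the Levi form characterization of Eastwood--Suria \cite{ES}. See also Hu--Zhang \cite{HZ} for a union problem with smooth boundaries.

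Without boundary regularity, the distance function gives only $q$-convexity with corners. The smoothing theorem of Diederich--Forn{\ae}ss \cite{DF} then gives vanishing from degree $n-[n/q]+1$ on. The Mittag-Leffler and Mayer--Vietoris arguments give vanishing from degree $q+1$ on; see V\^aj\^aitu \cite{Va} and the survey \cite{Co}. The difficulty is in degree $q$ itself, where one needs a Runge theorem for $(0,q-1)$ forms. To our knowledge, Corollary~\ref{union} and Theorem~\ref{levi} are new for $2\leq q\leq n-1$. Locally $q$-complete sets are also the subject of \cite{Al}, which we do not use; our hypothesis is purely cohomological.

For $q=0$, Theorem~\ref{ample} is due to de Fernex--K\"uronya--Lazarsfeld \cite{FKL}. The general case answers, for complex projective manifolds, a question of K\"uronya recorded by Totaro \cite[Sect.~11]{To}.

\medskip

Our proofs use the action of $z_j$ and $\pd/\pd z_j$ on Dolbeault cohomology. Laufer \cite{La} used this action to show that $H^q(\Om)$ is zero or infinite dimensional. Bernstein's inequality \cite{Be} says that a nonzero module over the Weyl algebra grows at least like $N^n$. A module of growth $O(N^n)$ therefore has finite length, a fact that Lyubeznik \cite{Ly} applied to local cohomology. Our spaces are not finitely generated and we must deal with their closures, so we estimate determinants in place of dimensions. We find that, along any increasing sequence of open sets, Runge approximation on a fixed compact set fails only a bounded number of times.

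We do not construct $q$-convex exhaustion functions, and we do not treat singular ambient spaces or sheaves that are coherent only on $\Om$. We also do not know whether Theorem~\ref{levi} holds for every open set; see Remark~\ref{spiral}.

Sections 2 and 3 contain the lower and the upper bound for the determinants. In Section 4 we compare the two bounds and prove Theorem~\ref{main}. Theorem~\ref{levi} is proved in Section 5, and Theorem~\ref{ample} in Appendix A.

\section{A Bernstein inequality for determinants}

We begin with the maximal volume principle of linear algebra; compare \cite{GT}.

\begin{lemma}\label{pivot}
Let $A$ be a finite complex matrix and let $\e>0$. There are sets $I$ of rows and $J$ of columns, with $|I|=|J|=r\geq0$ and $|\det A_{I,J}|\geq\e^r$, and there are numbers $c_j(y)$ with $|c_j(y)|\leq1$, such that for all rows $x$ and columns $y$
\[
\Bigl|A(x,y)-\sum_{j\in J}c_j(y)A(x,j)\Bigr|\leq\e .
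\]
\end{lemma}

\begin{proof}
Choose $I,J$ to maximize $\e^{-|I|}|\det A_{I,J}|$, the empty determinant being $1$. Set $c(y)=A_{I,J}^{-1}A_{I,y}$. By Cramer's rule and maximality, $|c_j(y)|\leq1$. The difference to be estimated vanishes if $x\in I$ or $y\in J$. Otherwise it equals $\pm\det A_{I\cup\{x\},J\cup\{y\}}/\det A_{I,J}$, which has modulus at most $\e$.
\end{proof}

Fix an integer $N\geq1$. Write $x\in\zz^{2n}$ as $(x',x'')\in\zz^n\times\zz^n$, and set
\[
Q_s=\{x\in\zz^{2n}\colon \max_j|x_j|\leq sN\},\qquad e(x,y)=\exp(2\pi i\,x'\cdot y''/N).
\]
The next result is a finite version of Bernstein's inequality. Its proof is modeled on Joseph's proof of that inequality; see \cite[Ch.~9]{Cou}.

\begin{prop}\label{lower}
Let $F\colon Q_6\to\cc$ satisfy $F(0)=1$. Then the matrix
\[
A(x,y)=e(x,y)F(x+y),\qquad x,y\in Q_3,
\]
has a minor of some order $r\geq N^n$ whose modulus is at least $(2N^{3n})^{-r}$.
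\end{prop}

\begin{proof}
Let $\e=(2N^{3n})^{-1}$. Apply Lemma~\ref{pivot} to the restriction of $A$ to $Q_3\times Q_2$, and to the transpose of its restriction to $Q_2\times Q_3$. We obtain two minors, sets $J,I\subset Q_2$ whose cardinalities are the orders of these minors, and coefficients of modulus at most $1$ such that
\begin{align}
\Bigl|A(x,y)-\sum_{j\in J}c_j(y)A(x,j)\Bigr|&\leq\e,\qquad x\in Q_3,\ y\in Q_2,\label{col}\\
\Bigl|A(x,y)-\sum_{i\in I}c'_i(x)A(i,y)\Bigr|&\leq\e,\qquad x\in Q_2,\ y\in Q_3.\label{row}
\end{align}
It remains to show that $|I|\geq N^n$ or $|J|\geq N^n$. Suppose that neither holds.

Let $S=\{0,\dots,N-1\}^{2n}$. For $k\in S$ and $x,y\in Q_2$, define
\[
B_k(x,y)=e(x,k)e(x,y)e(k,y)F(x+k+y).
\]
Then
\begin{equation}\label{two}
B_k(x,y)=e(x,k)A(x+k,y)=e(k,y)A(x,k+y).
\end{equation}
Since $|I||J|<N^{2n}=|S|$, there is a nontrivial combination $B=\sum_{k\in S}p_kB_k$ that vanishes on $I\times J$. Normalize it so that $\max|p_k|=|p_{k_0}|=1$. By \eqref{row} and the second expression in \eqref{two}, we have $|B(x,j)|\leq N^{2n}\e$ for $x\in Q_2$ and $j\in J$. By \eqref{col} and the first expression in \eqref{two}, we then get
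\[
|B(x,y)|\leq(|J|+1)N^{2n}\e\leq \tfrac12,\qquad x,y\in Q_2.
\]
Take $y\in S$ and $x=-y-k_0$. The last inequality becomes
\[
\Bigl|\sum_{k\in S}\frac{p_kF(k-k_0)}{e(k_0,k)}\,\frac{e(k,y)}{e(y,k)}\Bigr|\leq\frac12 .
\]
The functions $y\mapsto e(k,y)/e(y,k)$, $k\in S$, are the distinct characters of $(\zz/N\zz)^{2n}$. By orthogonality, each coefficient in the sum has modulus at most $1/2$. For $k=k_0$ this contradicts $|p_{k_0}F(0)|=1$.
\end{proof}

\section{An upper bound for determinants of periods}

By a \emph{current} we mean a continuous linear functional on $C^\infty_{(0,q)}(\cc^n)$. It has compact support, and it acts on forms that are smooth near its support. We call it \emph{closed} if it vanishes on exact forms. When $q=0$, ``exact'' means zero.

The following lemma is the \v Cech--Dolbeault isomorphism with bounds. It shows that a cohomology class is determined near a compact set by finitely many holomorphic functions of $n$ variables.

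\begin{lemma}\label{cech}
Let $K$ be a compact subset of an open set $U\subset\cc^n$. There are a neighborhood $U_0$ of $K$, a number $s>0$, finitely many points $z_\sigma$, forms $\omega_\sigma\in C^\infty_{(0,q)}(\cc^n)$ supported in the balls $B(z_\sigma,s)$, and linear maps
\[
h_\sigma\colon Z^q(U)\cap L^2(U)\to\cO(B(z_\sigma,4s))
\]
such that $\|h_\sigma f\|_{L^2}\leq C\|f\|_{L^2(U)}$ and $f-\sum_\sigma (h_\sigma f)\omega_\sigma$ is exact on $U_0$.
\end{lemma}

\begin{proof}
Choose $s$ so that $B(z,6s)\subset U$ for $z\in K$. Choose finitely many $z_i\in K$ and $\chi_i\in C_0^\infty(B(z_i,s))$ with $\sum\chi_i=1$ on a neighborhood $U_0$ of $K$. We use \v Cech cochains for the balls $B_i=B(z_i,6s)$, with coboundary $\delta$.

Set $c^0_i=f|_{B_i}$. Suppose that $c^k$ is a $k$-cocycle of smooth closed $(0,q-k)$ forms in $L^2$, with $k<q$. Intersections of the $B_i$ are bounded and convex. By \cite{Ho}, we can therefore solve $\db b^k=c^k$ with an $L^2$ bound. We take the minimal solution, which is linear in $c^k$ and smooth by ellipticity. Set $c^{k+1}=\delta b^k$. Then $c^q$ is a cocycle of holomorphic functions whose $L^2$ norms are at most $C\|f\|_{L^2(U)}$.

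For a $k$-cochain $b$, let
\[
\Lambda b=\sum\chi_{i_0}\db\chi_{i_1}\wedge\cdots\wedge\db\chi_{i_k}\wedge b_{i_0\dots i_k}.
\]
On $U_0$ we have $\sum\db\chi_i=0$, and hence $\db\Lambda b=\Lambda\delta b+(-1)^k\Lambda\db b$. Since $\Lambda c^0=f$, the form $f\pm\Lambda c^q$ is exact on $U_0$ for a sign depending only on $q$. For $\sigma=(i_0,\dots,i_q)$, take $z_\sigma=z_{i_0}$, $h_\sigma f=\mp c^q_\sigma$ and $\omega_\sigma=\chi_{i_0}\db\chi_{i_1}\wedge\cdots\wedge\db\chi_{i_q}$. We keep only those $\sigma$ with $\omega_\sigma\neq0$. For these, $B(z_\sigma,4s)$ is contained in $B_{i_0}\cap\cdots\cap B_{i_q}$.
\end{proof}

We now expand in Taylor series, as in the method of interpolation determinants.

\begin{prop}\label{upper}
Let $K,U$ be as above. There is a constant $C_0=C_0(K,U,q)$, and for each $m$ there is a constant $C_m'$, with the following property. Let $S_1,\dots,S_R$ be closed currents with $|S_\mu(\varphi)|\leq\Gamma\|\varphi\|_{C^m(K)}$. Let $f_1,\dots,f_R\in Z^q(U)$ satisfy $\|f_\nu\|_{L^2(U)}\leq\Gamma$. Then
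\[
|\det(S_\mu(f_\nu))|^{1/R}\leq C_m'R\,\Gamma^2\,2^{-\frac12(R/C_0)^{1/n}}.
\]
\end{prop}

\begin{proof}
Let $C_0\geq1$ bound the number of indices $\sigma$ in Lemma~\ref{cech}. As $S_\mu$ is closed,
\[
S_\mu(f_\nu)=\sum_\sigma S_\mu\bigl((h_\sigma f_\nu)\omega_\sigma\bigr).
\]
For $l\geq0$, replace $h_\sigma f_\nu$ by its Taylor polynomial of degree $<l$ at $z_\sigma$. The resulting matrix has rank at most $C_0l^n$. By the Cauchy inequalities, the Taylor remainder is $O(2^{-l}\Gamma)$ in $C^m(B(z_\sigma,s))$. Thus each entry changes by $O(2^{-l}\Gamma^2)$.

It follows that the $k$-th largest singular value of $(S_\mu(f_\nu))$ is $O(R\Gamma^22^{-l})$ whenever $k>C_0l^n$. Taking the largest such $l$, we bound it by $C_m'R\Gamma^22^{-(k/C_0)^{1/n}}$. Now multiply over $k\leq R$ and use $\sum_{k\leq R}k^{1/n}\geq\frac12R^{1+1/n}$.
\end{proof}

\section{Proof of Theorem~\ref{main} via finite length}

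We first prove a detailed version of the approximation theorem in $\cc^n$. The bound in it does not depend on the sequence of open sets.

\begin{thm}\label{length}
Let $K$ be a compact subset of an open set $U\subset\cc^n$. There is a constant $\ell_0=\ell_0(K,U,q)$ with the following property. Let $U\subset\Om_1\subset\Om_2\subset\cdots$ be open sets in $\cc^n$. Let $\mathcal N_j$ be the space of currents supported in $K$ that vanish on $Z^q(\Om_j)$. Then $\mathcal N_j\neq\mathcal N_{j+1}$ for at most $\ell_0$ values of $j$.
\end{thm}

\begin{proof}
The spaces $\mathcal N_j$ increase with $j$ and consist of closed currents. Suppose that the inclusion is strict at $j_1<\cdots<j_\ell$. Choose $T_i\in\mathcal N_{j_i+1}$ and $f_i\in Z^q(\Om_{j_i})$ with $T_i(f_i)=1$. Write $K_s=\{z\colon\operatorname{dist}(z,K)\leq s\}$, and fix $d>0$ with $K_{4d}\subset U$.

\medskip
\noindent\emph{Step 1. Translations.} We claim that
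\begin{equation}\label{vanish}
T_i\bigl(e^{b\cdot z}f_l(z+a)\bigr)=0\qquad\text{for } l>i,\quad b\in\cc^n,\quad |a|<4d.
\end{equation}
Here translations and derivatives act on the coefficients of a form. Let $\iota_k$ be contraction with $\pd/\pd\ov z_k$. Since $f_l$ is closed, $\pd f_l/\pd\ov z_k=\db\iota_kf_l$. Since $T_i$ is closed, the left side of \eqref{vanish} is therefore holomorphic in $a$. Its derivatives at $a=0$ are $T_i(e^{b\cdot z}\pd_z^\alpha f_l)$. They vanish because $e^{b\cdot z}\pd_z^\alpha f_l\in Z^q(\Om_{j_l})$ and $\Om_{j_l}\supset\Om_{j_i+1}$. This proves \eqref{vanish}.

\medskip
\noindent\emph{Step 2. A large determinant.} Let $\eta=d/(3\sqrt n)$ and $N\geq2$. For $x\in\zz^{2n}$, define
\[
(\pi_xf)(z)=\exp(2\pi i\,x''\cdot z/\eta)\,f(z+\eta x'/N).
\]
These operators commute with $\db$ and satisfy $\pi_x\pi_y=e(x,y)\pi_{x+y}$. For $x\in Q_3$ the translation has length at most $d$.

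Apply Proposition~\ref{lower} to $F_i(x)=T_i(\pi_xf_i)$. We get sets $I_i,J_i\subset Q_3$ of a common cardinality $r_i\geq N^n$ such that
\[
\bigl|\det\bigl(T_i(\pi_x\pi_yf_i)\bigr)_{x\in I_i,\,y\in J_i}\bigr|\geq(2N^{3n})^{-r_i}.
\]
Let $\mathbf A$ be the matrix with rows $(i,x)$, $x\in I_i$, with columns $(l,y)$, $y\in J_l$, and with entries $T_i(\pi_x\pi_yf_l)$. Its order $R=\sum r_i$ satisfies $\ell N^n\leq R\leq \ell(7N)^{2n}$. By \eqref{vanish}, $\mathbf A$ is block triangular. Hence
\begin{equation}\label{big}
|\det\mathbf A|^{1/R}\geq(2N^{3n})^{-1}.
\end{equation}

\medskip
\noindent\emph{Step 3. Comparison.} For $x\in Q_3$ and $z\in K_{4d}$, the exponential factor in $\pi_x$ has modulus at most $e^{C_1N}$, where $C_1$ depends only on $K$ and $d$. Let $m$ bound the orders of the $T_i$. The currents $T_i\circ\pi_x$ are closed, and the forms $\pi_yf_l$ are closed near $K_{3d}$. They satisfy the hypotheses of Proposition~\ref{upper} for the compact set $K_{2d}$ and the interior of $K_{3d}$, with
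\[
\Gamma=CN^me^{C_1N}.
\]
The constants $C$ and $m$ depend on $T_i,f_i$, but not on $N$. Combining Proposition~\ref{upper} with \eqref{big}, we obtain
\[
\frac{\log2}{2}\Bigl(\frac{\ell}{C_0}\Bigr)^{1/n}N\leq\frac{\log2}{2}\Bigl(\frac{R}{C_0}\Bigr)^{1/n}\leq2C_1N+O(\log N).
\]
Letting $N\to\infty$ gives $\ell\leq C_0(4C_1/\log2)^n$. The right side depends only on $K,U,q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a) Assume first that $X=\cc^n$ and $V$ is the trivial line bundle. A compact set $K\subset\Om$ lies in all but finitely many $\Om_j$. By Theorem~\ref{length}, the spaces $\mathcal N_j$ are constant for $j\geq j(K)$, say. A linear functional that is continuous for the seminorm of $C^m(K)$ is a current supported in $K$. By the Hahn--Banach theorem, for $l\geq j\geq j(K)$, every form in $Z^q(\Om_j)$ can be approximated in $C^m(K)$ by forms in $Z^q(\Om_l)$.

Exhaust $\Om$ by compact sets $K^1=K,K^2,\dots$, each in the interior of the next. Choose $j_1<j_2<\cdots$ with $j_i\geq j(K^i)$. Given $f_1\in Z^q(\Om_{j_1})$, an integer $m$ and $\e>0$, we find successively $f_{i+1}\in Z^q(\Om_{j_{i+1}})$ with
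\[
\|f_{i+1}-f_i\|_{C^{m+i}(K^i)}<2^{-i}\e.
\]
The limit of $f_i$ belongs to $Z^q(\Om)$ and is within $\e$ of $f_1$ in $C^m(K)$.

In general, embed $X$ as a closed submanifold of some $\cc^{n'}$. By \cite{DG}, there is a holomorphic retraction $r$ from a neighborhood of $X$ onto $X$. Since $X$ is Stein, $V$ is a holomorphic direct summand of a trivial bundle. So a form in $Z^q(\Om_j,V)$ is a finite tuple of forms in $Z^q(\Om_j)$. Pull these back by $r$, and apply the case just proved to $K$ and the open sets $r^{-1}(\Om_j)$. Then restrict the approximations to $X$ and project them to $V$.

(b) Exhaust $\Om$ by compact sets $K^i$ as above. Let $j_1<j_2<\cdots$ be indices given by (a) for $K^i$ in degree $q-1$. Choose $u_i$ with $\db u_i=f$ on $\Om_{j_i}$. Then $u_{i+1}-u_i\in Z^{q-1}(\Om_{j_i},V)$. By (a), we may subtract from $u_2,u_3,\dots$, in turn, forms in $Z^{q-1}(\Om,V)$ so that $\|u_{i+1}-u_i\|_{C^i(K^i)}<2^{-i}$. Then $u=\lim u_i$ is smooth on $\Om$ and $\db u=f$.
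\end{proof}

\begin{proof}[Proof of Corollary~\ref{union}]
The vanishing statement is immediate from Theorem~\ref{main}(b). Suppose that all $H^q(\Om_j,V)$ are Hausdorff. A limit of exact forms on $\Om$ is then exact on each $\Om_j$, and hence on $\Om$.
\end{proof}

\begin{rem}
For a relatively compact $a_q$ domain $D$ in a Stein manifold, $H^q(D)$ is finite dimensional \cite{AG,Ho}, and hence zero \cite{La}. Therefore $H^q(\Om,V)=0$ for every increasing union $\Om$ of such domains. No uniformity of their Levi forms is required.
\end{rem}

\section{Proof of Theorem~\ref{levi} via bumping in auxiliary variables}

Grauert's method enlarges a domain by small bumps. This is not available on $\pd\Om$, which has no strict convexity. We introduce new variables $w$ and make the bumps in $w$. A Cauchy integral in $z-w$ then converts the gain in $w$ into a gain in $z$.

The continuity of $\pd\Om$ is used only through the next lemma.

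\begin{lemma}\label{push}
Let $\Om\subset\cc^n$ be a bounded domain with continuous boundary. For each compact $K\subset\Om$ and each $\eta>0$, there is a smooth map $\rho\colon\Om\to\Om$ such that
\begin{equation}\label{retract}
\rho(\Om)\Subset\Om,\qquad |\rho(z)-z|<\eta\ \text{ on }\Om,\qquad \rho(z)=z\ \text{ near }K.
\end{equation}
\end{lemma}

\begin{proof}
Cover $\pd\Om$ by finitely many balls $B_i$ disjoint from $K$, with vectors $v_i$ such that $z+tv_i\in\Om$ for $z\in\ov\Om\cap B_i$ and all sufficiently small $t>0$, uniformly in $z$. Take $\chi_i\in C_0^\infty(B_i)$ with $\chi_i\geq0$ and $\sum\chi_i>0$ on $\pd\Om$. For small $t$, the map $z\mapsto z+t\chi_i(z)v_i$ preserves $\ov\Om$ and $\Om$, and it sends $\ov\Om\cap\{\chi_i>0\}$ into $\Om$. The composition of these maps sends $\ov\Om$ into $\Om$ and satisfies \eqref{retract}.
\end{proof}

We also need a standard permanence property.

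\begin{lemma}\label{hered}
Let $G\subset\cc^n$ be $q$-acyclic and let $W\subset\cc^n\times\cc^k$ be a Stein open set. Then $(G\times\cc^k)\cap W$ is $q$-acyclic.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be a countable cover of $G$ by balls. The cohomology of $G\times W$ is computed by the \v Cech complex $C^\bullet(\mathcal U,\cO)\widehat\otimes\cO(W)$. The completed tensor product with the nuclear Fr\'echet space $\cO(W)$ preserves kernels and surjections of Fr\'echet spaces. Hence $G\times W$ is $q$-acyclic.

Let $Y$ be a smooth hypersurface in a $q$-acyclic manifold, defined by a global function $h$ with $dh\neq0$ on $Y$. The sequence $0\to\cO\xrightarrow{h}\cO\to\cO_Y\to0$ shows that $Y$ is $q$-acyclic. Apply this $n$ times, to the equations $z_j=\zeta_j$ for $z\in G$ and $(\zeta,w)\in W$.
\end{proof}

From now on, $\Om$ satisfies the hypotheses of Theorem~\ref{levi}. For $s>0$, set
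\[
\Om[s]=\{(z,w)\in\Om\times\cc^n\colon|z_j-w_j|>s,\ 1\leq j\leq n\}.
\]

\begin{lemma}\label{bump}
Let $0<s<\eta$. Every class in $H^q(\Om[\eta])$ agrees on $\Om[2\eta]$ with a class in $H^q(\Om[s])$.
\end{lemma}

\begin{proof}
Fix a ball $B_0\supset\ov\Om$. For a continuous function $\psi$ on $B_0$, let
\[
W_\psi=\{(z,w)\in B_0\times\cc^n\colon|z_j-w_j|>e^{\psi(z)},\ 1\leq j\leq n\},\qquad
\Om_\psi=W_\psi\cap(\Om\times\cc^n).
\]
When $\psi$ is plurisubharmonic, $W_\psi$ is Stein. Take $\psi_0=\log\eta+\e|z|^2$ with $\e>0$ so small that $\Om[2\eta]\subset\Om_{\psi_0}\subset\Om[\eta]$.

Cover $\ov\Om$ by open sets $B_1,\dots,B_k$ such that each $\Om\cap B_i$ is $q$-acyclic. Choose $\chi_i\in C_0^\infty(B_i)$ with $\chi_i\geq0$ and $\sum\chi_i=1$ on $\ov\Om$. Fix $\delta>0$ such that all functions $\psi_i=\psi_0-\delta(\chi_1+\cdots+\chi_i)$ are plurisubharmonic. We have
\[
\Om_{\psi_i}=\Om_{\psi_{i-1}}\cup\bigl(\Om_{\psi_i}\cap\{z\in B_i\}\bigr).
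\]
The two sets on the right meet in $((\Om\cap B_i)\times\cc^n)\cap W_{\psi_{i-1}}$, which is $q$-acyclic by Lemma~\ref{hered}. By Mayer--Vietoris, $H^q(\Om_{\psi_i})\to H^q(\Om_{\psi_{i-1}})$ is onto. Since $\Om_{\psi_k}=\Om_{\psi_0-\delta}$, the map $H^q(\Om_{\psi_0-\delta})\to H^q(\Om_{\psi_0})$ is onto.

The same $\delta$ works when a constant is added to $\psi_0$. After finitely many repetitions we reach a set that contains $\Om[s]$.
\end{proof}

\begin{prop}\label{extend}
Assume in addition that $\Om$ is $(q+1)$-acyclic. For each open $G\Subset\Om$ there is an open set $U$, with $G\subset U\Subset\Om$, having the following property. If $U'\Subset\Om$ is open and contains $U$, then each $f\in Z^q(U)$ is cohomologous on $G$ to a form in $Z^q(U')$.
\end{prop}

\begin{proof}
Let $\Delta_t$ be the closed polydisc of radius $t$ about $0$. Choose $\eta>0$ with $K=\ov G+\Delta_{3\eta}\subset\Om$. Let $\rho$ satisfy \eqref{retract}, and let $U\Subset\Om$ be a neighborhood of $\ov{\rho(\Om)}$. Note that $K\subset U$. Write $dz=dz_1\wedge\cdots\wedge dz_n$, and define $dw$ in the same way.

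\medskip
\noindent\emph{Step 1. Integration over tori.} Let $\mathcal K(s)$ be the complex, under $d$, of smooth forms on $\Om[s]$ that are divisible by $dw$. Let $t>s$, and let $G'$ be an open set with $G'+\Delta_t\subset\Om$. Define
\[
\Phi_t(w,\theta)=(w+te^{i\theta},w),\qquad I_t\Theta=\int_{\theta\in(\mathbf R/2\pi\zz)^n}\Phi_t^*\Theta,
\]
where $w\in G'$ and $e^{i\theta}=(e^{i\theta_1},\dots,e^{i\theta_n})$. If $\Theta\in\mathcal K(s)$ has degree $2n+k$, then $I_t\Theta$ has degree $n+k$ and is divisible by $dw$. So it is an $(n,k)$ form on $G'$, and on such forms $d=\db$. Integration over the torus commutes with $d$ up to sign. Thus a closed $\Theta$ of degree $2n+q$ defines a class $[I_t\Theta]\in H^q(G')$, which vanishes when $\Theta$ is exact in $\mathcal K(s)$. The homotopy $\Phi_\tau$ fixes $w$. Hence the class does not change when $t$ is replaced by any $\tau\in(s,t)$.

\medskip
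\noindent\emph{Step 2. Extension to $\Om[\eta]$.} Given $f\in Z^q(U)$, the form
\[
\Theta_0=\frac{f(z)\wedge dz\wedge dw}{(z_1-w_1)\cdots(z_n-w_n)}
\]
is $d$-closed where $z\in U$ and all $z_j\neq w_j$. By \eqref{retract}, its pull-back $\Theta$ under $(z,w)\mapsto(\rho(z),w)$ is a closed element of $\mathcal K(\eta)$. Since $\rho$ is the identity near $K$, on $G$ we have
\[
I_{3\eta}\Theta=I_{3\eta}\Theta_0=c\,dw\wedge f_{3\eta},\qquad
f_t(w):=\frac1{(2\pi)^n}\int f(w+te^{i\theta})\,d\theta,
\]
with a constant $c\neq0$. The integral of $\pd_{\theta_j}[f(w+te^{i\theta})]$ is zero, and $\pd f/\pd\ov z_j=\db\iota_jf$. These two facts give
\[
\frac{\pd f_t}{\pd t}=\frac2{(2\pi)^n}\,\db\int\sum_je^{-i\theta_j}(\iota_jf)(w+te^{i\theta})\,d\theta .
\]
So $f_{3\eta}-f$ is exact on $G$. After dividing $\Theta$ by $c$, we may assume that $[I_{3\eta}\Theta]=[f]$ in $H^q(G)$.

\medskip
\noindent\emph{Step 3. Reduction to pure type.} The form $\Theta$ has components of type $(2n-i,q+i)$ with $0\leq i\leq n$. Let $i$ be the largest index of a nonzero component, and suppose that $i>0$. This component is $\db$-closed. It can be written as $dw\wedge\sum_Jdz^J\wedge\theta_J$ with $\theta_J\in Z^{q+i}(\Om[\eta])$. By Lemma~\ref{hered}, $\Om[\eta]$ is $(q+1)$-acyclic, so $\theta_J=\db v_J$. Subtracting $\pm d(dw\wedge\sum dz^J\wedge v_J)$ from $\Theta$ lowers $i$. Hence $\Theta$ is cohomologous in $\mathcal K(\eta)$ to $g\wedge dz\wedge dw$ for some $g\in Z^q(\Om[\eta])$.

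Choose $s\in(0,\eta)$ with $U'+\Delta_{2s}\subset\Om$. By Lemma~\ref{bump}, there is $g'\in Z^q(\Om[s])$ such that $g-g'$ is $\db$-exact on $\Om[2\eta]$. Then $\Theta'=g'\wedge dz\wedge dw$ is closed in $\mathcal K(s)$ and cohomologous to $\Theta$ in $\mathcal K(2\eta)$. By Step 1, in $H^q(G)$ we have
\[
[f]=[I_{3\eta}\Theta]=[I_{3\eta}\Theta']=[I_{2s}\Theta'].
\]
The form $I_{2s}\Theta'$ is defined and closed on $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{levi}]
We use descending induction on $q$, the case $q>n$ being trivial. The hypothesis for $q$ implies the hypothesis for $q+1$. So we may assume that $\Om$ is $(q+1)$-acyclic.

Fix an open $G\Subset\Om$. Take $U$ from Proposition~\ref{extend}, and choose $U\Subset U''\Subset U'\Subset\Om$. Apply Lemma~\ref{cech} to $\ov U\subset U''$, and set $\mathcal Cf=\sum(h_\sigma f)\omega_\sigma$. The form $\mathcal Cf-f$ is exact on $U$, and $\|\mathcal Cf\|_{C^m(\ov U)}\leq C_m\|f\|_{L^2(U'')}$ for every $m$. Hence $\mathcal C\colon Z^q(U')\to Z^q(U)$ is a compact operator. Consider the Fr\'echet space
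\[
E=\{(f,v)\in Z^q(U)\times C^\infty_{(0,q-1)}(G)\colon f=\db v\text{ on }G\}.
\]
By Proposition~\ref{extend}, the map
\[
Z^q(U')\times E\to Z^q(U),\qquad(f',f,v)\mapsto\mathcal Cf'+f,
\]
is onto. By L.~Schwartz's theorem \cite{Sc}, a compact perturbation of a surjection between Fr\'echet spaces has range of finite codimension. Thus the forms that are exact on $G$ have finite codimension in $Z^q(U)$.

In particular, the image of $H^q(\Om)\to H^q(G)$ is finite dimensional. We now use Laufer's argument. The operators $z_1$ and $\pd/\pd z_1$ act on this image, and their commutator is the identity. Taking traces shows that the image is zero. So every form in $Z^q(\Om)$ is exact on every open $G\Subset\Om$. By Theorem~\ref{main}(b), $H^q(\Om)=0$.
\end{proof}

\begin{rem}\label{spiral}
The proof applies to every bounded open set that admits maps $\rho$ satisfying \eqref{retract}. Such maps do not always exist. A thin strip that spirals infinitely often toward a circle has none for small $\eta$. This is the only point at which our argument fails for an arbitrary bounded open set.
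\end{rem}

\appendix
\section{An asymptotic criterion for $q$-ample line bundles}

We prove Theorem~\ref{ample}, working in the Zariski topology. No closures occur here, so dimensions can be used in place of determinants.

If $L$ is $q$-ample, then so is $L-tA$ for small $t$, by the openness of the $q$-ample cone \cite[Sect.~8]{To}. This gives the necessity of the condition.

Assume now that the condition holds. Write $h^i(m,a)=\dim H^i(M,L^m\otimes A^{-a})$. By restricting to very ample divisors, as in \cite{Ku}, one sees that $h^i(m,a)$ changes by $O((1+|m|+|a|)^{n-1})$ when $m$ or $a$ changes by $1$. So the hypothesis holds uniformly: for each compact interval $J\subset(0,t_0)$ and each $i>q$,
\begin{equation}\label{unif}
\max_{a/m\in J}h^i(m,a)=o(m^n),\qquad m\to\infty.
\end{equation}

Replace $A$ by a power, and rescale $t_0$ accordingly. We can then find sections $g_1,\dots,g_\nu$ of $A$ without common zeros such that, on each set $\{g_l\neq0\}$, the bundle $L$ is trivial and there are regular functions $x_1,\dots,x_n$ whose differentials form a frame.

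\begin{lemma}\label{kill}
There is an integer $C\geq1$ with the following property. Let $j\geq1$ and $1\leq l\leq\nu$. If
\[
g_l^{3Cj}\colon H^i(M,L^m\otimes A^{-a-3Cj})\to H^i(M,L^m\otimes A^{-a})
\]
is not zero, then $h^i(m,a+Cj)\,h^i(m,a+2Cj)\geq j^{2n}/(2n)!$.
\end{lemma}

\begin{proof}
Let $Y$ be the divisor of $g=g_l$. Identify $L^m\otimes A^b$ with the subsheaf $L^m(bY)$ of the sheaf of sections of $L^m$ with poles along $Y$. Multiplication by $g$ becomes an inclusion. Let $\pd_1,\dots,\pd_n$ be the vector fields dual to $dx_1,\dots,dx_n$. Through the trivialization of $L$ on $M\setminus Y$, the Weyl algebra generated by $x_k,\pd_k$ acts on the sections with poles.

There is $C$, independent of $m$ and $b$, such that $x_k$ and $\pd_k$ map $L^m(bY)$ into $L^m((b+C)Y)$. Indeed, in local frames on $M$, the operator $\pd_k$ has the form $\pd_k+m\phi+b\psi$, where the vector field $\pd_k$ and the functions $\phi,\psi$ have fixed poles along $Y$. Let $\mathcal W_j$ be the space of operators of degree at most $j$ in $x_k,\pd_k$. Set
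\[
E_k=H^i\bigl(M,L^m((-a-3Cj+kCj)Y)\bigr),\qquad0\leq k\leq3.
\]
Each element of $\mathcal W_j$ induces linear maps $E_k\to E_{k+1}$, compatibly with sums and products.

Let $u\in E_0$ have nonzero image in $E_3$. We claim that the map $\mathcal W_j\to\operatorname{Hom}(\mathcal W_ju,E_2)$ is injective, where $\mathcal W_ju\subset E_1$. Let $P\in\mathcal W_j$ be nonzero. At most $j$ commutators with the generators turn $P$ into a nonzero constant. So $1=\sum_kQ_kPQ_k'$ with $Q_k,Q_k'\in\mathcal W_j$. If $P$ vanished on $\mathcal W_ju$, the image of $u$ in $E_3$ would be zero. This proves the claim. Hence $\dim E_1\dim E_2\geq\dim\mathcal W_j=\binom{j+2n}{2n}$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{ample}]
We show by descending induction on $i>q$ that, for each compact interval $J\subset(0,t_0)$,
\begin{equation}\label{zero}
h^i(m,a)=0\qquad\text{for $a/m\in J$ and large $m$.}
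\end{equation}
This is trivial for $i>n$. Let $j=[\e m]$ and $k=3Cj$. Here $\e>0$ is so small that $(a+lk)/m$ stays in a fixed compact subinterval of $(0,t_0)$ for $0\leq l\leq\nu$. Set $\mathcal G=L^m\otimes A^{-a}$. The Koszul complex of $g_1^k,\dots,g_\nu^k$ is an exact sequence
\[
0\to\mathcal G\otimes A^{-\nu k}\to\cdots\to(\mathcal G\otimes A^{-k})^{\oplus\nu}\to\mathcal G\to0.
\]
By the induction hypothesis, its terms have no cohomology in degrees $>i$ when $m$ is large. So $H^i(M,\mathcal G\otimes A^{-k})^{\oplus\nu}\to H^i(M,\mathcal G)$ is onto. By Lemma~\ref{kill} and \eqref{unif}, this map is zero for large $m$. This proves \eqref{zero}.

We finish with the usual argument for Castelnuovo--Mumford regularity; compare \cite{To}. Suppose that $h^i(m,a')=0$ for all $i>q$ and $a<a'\leq a+\nu$. The Koszul complex with $k=1$ then gives $h^i(m,a)=0$ for all $i>q$. Starting from \eqref{zero}, we get
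\[
h^i(m,a)=0\qquad\text{for } i>q,\quad a\leq t_0m/2,\quad m\text{ large}.
\]
A coherent sheaf $\mathcal F$ has a left resolution by finite sums of powers of $A$. Only its first $n+1$ terms affect the cohomology, and they do not depend on $m$. Therefore $H^i(M,\mathcal F\otimes L^m)=0$ for $i>q$ and large $m$.
\end{proof}

\end{document}
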